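\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\numberwithin{equation}{section}

\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}

\title{The ternary problem for products of primes from a sparse set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\cP$ be any set of primes having at least $x^{\sigma}$ elements up to $x$ for all large $x$, where $\sigma>5/6$. We prove that every large integer in some residue class is a sum of three products of primes from $\cP$. If no non-principal Dirichlet character is trivial on nearly all of $\cP$, every large odd integer is such a sum.

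The primes used can be taken to be very small. In particular, every large $N$ is a sum of three $(\log N)^{6+\varepsilon}$-smooth numbers, and the exponent in the $xyz$ conjecture of Lagarias and Soundararajan is at most $6$. Their bound was $8$, under the generalized Riemann hypothesis. Our proof is unconditional. It combines the circle method with $\ell_2$ and $\ell_\infty$ bounds on the arcs of each height, and uses nothing about zeros of $L$-functions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Results}
Given a set of primes $\cP$, call a positive integer a \emph{$\cP$-number} if all of its prime factors lie in $\cP$. The ternary problem for $\cP$ asks which integers are sums of three $\cP$-numbers. It has been solved for sets $\cP$ that are dense, and for particular sets whose distribution is understood in detail. We will assume only a lower bound on the counting function:
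\begin{equation}\label{eq:size}
\#\{p\in\cP: p\le x\}\ge x^{\sigma}\qquad\text{for all large $x$}.
\end{equation}

\begin{main}
Let $\cP$ be any set of primes satisfying \eqref{eq:size} with $\sigma>5/6$. Then there is a residue class all of whose large members are sums of three $\cP$-numbers. If, in addition,
\[
\sum_{p\in\cP,\ \chi(p)\ne1}p^{-3/4}=\infty
\]
for every non-principal Dirichlet character $\chi$, then every large odd integer is a sum of three $\cP$-numbers.
\end{main}

Some condition on characters is needed in the second statement, as the primes $p\equiv1\bmod q$ show. Ours involves no uniformity in $\chi$. It holds, for instance, for every set of primes of lower relative density greater than $1/2$.

We will prove more. The number of variables may be any $k\ge3$, each variable may have its own set of primes, and only primes up to a power of $\log N$ are needed. Fix sets of primes $\cP_1,\dots,\cP_k$, a real $\kappa>0$, and non-zero, pairwise coprime integers $c_1,\dots,c_k$. Let $R(N,X)$ count the solutions of
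\[
c_1n_1+\dots+c_kn_k=N
\]
in which each $n_i\le X$ is a $\cP_i$-number with no prime factor above $(\log X)^\kappa$. We consider two regimes:
\begin{itemize}
\item[(A)] all $c_i$ are positive, and $X=N\to\infty$;
\item[(B)] the $c_i$ are not all of one sign, $N$ is fixed, and $X\to\infty$.
\end{itemize}

\begin{thm}\label{thm:general}
Let $k\ge3$. Assume that $\cP_1,\dots,\cP_k$ satisfy \eqref{eq:size}, and that
\begin{equation}\label{eq:theta}
\frac12+\frac1k<\theta<\sigma-\frac1\kappa .
\end{equation}
In either regime, the following hold for all large $X$.
\begin{enumerate}
\item[(i)] There is a residue class such that $R(N,X)\gg X^{k\theta-1}$ for $N$ in that class.
\item[(ii)] Suppose that, for some $\gamma>2/k$,
\begin{equation}\label{eq:char}
\sum_{p\in\cP_i,\ \chi(p)\ne1}p^{-\gamma}=\infty
\end{equation}
for all $i$ and all non-principal $\chi$. Then $R(N,X)\gg X^{k\theta-1}$ whenever $N\equiv c_1+\dots+c_k\bmod 2$.
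\end{enumerate}
\end{thm}

The Main Theorem is the case $k=3$, $c_1=c_2=c_3=1$, with $\kappa$ large. At the other extreme, we may let $\sigma$ be close to $1$ and make $\kappa$ small. An integer is \emph{$y$-smooth} if it has no prime factor above $y$.

\begin{cor}\label{cor:smooth}
Let $\kappa>6$.
\begin{enumerate}
\item[(a)] Every large $N$ is a sum of three positive $(\log N)^\kappa$-smooth integers.
\item[(b)] There are infinitely many triples of coprime positive integers with $a+b=c$ and $abc$ being $(\log c)^\kappa$-smooth.
\item[(c)] For large $s$, the equation $a+b=c$ has at least $\exp(s^{1/\kappa})$ solutions in coprime positive integers composed of the first $s$ primes.
\end{enumerate}
\end{cor}

We do not claim that $5/6$ or $6$ is optimal. A counting argument shows only that the Main Theorem fails for $\sigma<1/3$. The conjectured threshold in (b) is $3/2$, and this remains open.

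\subsection{History}

\subsubsection{Dense sets of primes}
Vinogradov \cite{Vin} showed that all large odd integers are sums of three primes. Shao \cite{Shao} showed that the primes may be taken from any set of lower relative density above $5/8$, and that $5/8$ is sharp.

For $\cP$-numbers, one can appeal to the theory of multiplicative functions. De la Bret\`eche and Granville \cite{BG} counted solutions of ternary linear equations with arbitrary bounded multiplicative weights. Matthiesen \cite{Mat} treated systems of linear equations for a large class of multiplicative functions. These methods apply to sets of integers whose density is at least a negative power of $\log x$. Under \eqref{eq:size}, the $\cP$-numbers may have density $x^{\sigma-1+o(1)}$. To our knowledge, the Main Theorem was not previously known for any $\sigma<1$.

\subsubsection{Smooth numbers}
Balog and S\'ark\"ozy \cite{BS} wrote every large $N$ as a sum of three $y$-smooth numbers with $y=\exp(3\sqrt{\log N\log\log N})$.

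Lagarias and Soundararajan \cite{LS1} considered the infimum $\kappa_0$ of the exponents $\kappa$ for which Corollary \ref{cor:smooth}(b) holds. Their $xyz$ conjecture, in its strong form, states that $\kappa_0=3/2$. They showed that the $abc$ conjecture implies $\kappa_0\ge1$, and that the generalized Riemann hypothesis implies $\kappa_0\le8$ \cite{LS2}.

Harper \cite{Har} proved unconditionally that $\kappa_0$ is finite. He obtained an asymptotic formula for the number of $y$-smooth solutions of $a+b=c$ when $y\ge(\log x)^C$, with $C$ a large unspecified constant. Drappeau and Shao \cite{DS} treated representations of a given integer in a range of the same shape. These works give asymptotic formulas, whereas we give only lower bounds. Our weaker aim leaves us free to choose the weights.

\subsection{Main ideas}
We let each $n_i$ be a random $\cP_i$-number of size about $X$, and show that $\sum c_in_i=N$ with probability $\gg1/X$. Write $S_n(\alpha)=\EE\,e(\alpha n)$. Since we know almost nothing about $\cP$, we can evaluate $S_n$ on a bounded number of major arcs only. On the rest of the circle, we therefore cannot afford to lose any factor that grows with $X$.

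\subsubsection{Minor arcs}
Helfgott met the same constraint in his proof of the ternary Goldbach conjecture \cite[\S\S5--6]{Hel}, and we adopt his way of dealing with it. One sorts the arcs by their height $H$, and multiplies an $\ell_\infty$ bound on the arcs of each height by an $\ell_2$ bound on those arcs alone. His $\ell_2$ bound, which builds on ideas of Heath-Brown and Ramar\'e, uses the fact that the sum is supported on primes. Our numbers have many small prime factors, so we need a different source for it.

We build $n$ out of many independent factors. At height $H$, we freeze all of them except for a subproduct of size about $H^2$. Multiplication by the frozen part sends the arcs of height $H$ to the extreme minor arcs of the shorter sum. There Parseval's identity and a bilinear estimate of Vinogradov's type are both efficient. They give a normalized $\ell_2$ mass of $H^{2-2\theta}$ and a supremum of $H^{1/2-\theta}$. The product of these decays precisely when $\theta>5/6$.

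Factoring smooth numbers at a point that depends on $\alpha$ is a standard way to get $\ell_\infty$ bounds; see \cite{Har}. Here it gives the $\ell_2$ bound as well. The frozen part may share a factor with the denominator of the arc, and we handle this by cutting at a stopping time.

\subsubsection{Major arcs}
One further factor of $n$, of bounded size, spreads $n$ over residue classes and over an interval. This factor depends on the number of major arcs. It is therefore essential that the constant in the minor-arc bound be independent of it. We arrange this by making each prime unlikely to divide it.

\section{Preliminaries}

\subsection{Notation}
We write $e(t)=e^{2\pi it}$, and $\|t\|$ for the distance from $t$ to the nearest integer. The letter $p$ denotes a prime. A \emph{random integer} is a random variable taking finitely many positive integer values.

The parameters $k,\sigma,\kappa,\theta$ are fixed and satisfy \eqref{eq:theta}. In particular, $\kappa>2$ and $\kappa\sigma>1$. We also fix $\gamma\in(2/k,\sigma)$. For Theorem \ref{thm:general}(i), any such $\gamma$ will do. For (ii), we take one satisfying \eqref{eq:char}; this is possible because decreasing $\gamma$ preserves \eqref{eq:char}. Finally, we fix $\beta$ with
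\begin{equation}\label{eq:beta}
\frac2k<\beta<\min(\gamma,\ \theta,\ 2\sigma-1),
\end{equation}
as \eqref{eq:theta} allows. All implied constants may depend on these parameters.

\subsection{Spread random integers}
Let $\lambda$ be a non-negative function on the primes. A random integer $n$ is \emph{$\lambda$-spread} if
\[
\PP(d\mid n)\le\prod_{p^a\|d}\lambda(p)^a\qquad\text{for every $d\ge1$}.
\]
For example, a random prime that equals each $p$ with probability at most $\lambda(p)$ is $\lambda$-spread. A mixture of $\lambda$-spread laws is $\lambda$-spread. If a $\lambda$-spread integer is conditioned on an event of probability at least $1/2$, the result is $2\lambda$-spread.

\begin{lem}\label{lem:spread}
If $n$ is $\lambda$-spread, $n'$ is $\mu$-spread, and they are independent, then $nn'$ is $(\lambda+\mu)$-spread.
\end{lem}

\begin{proof}
If $d\mid nn'$, then $d=d_1d_2$ with $d_1\mid n$ and $d_2\mid n'$. Summing over such factorizations,
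\[
\PP(d\mid nn')\le\prod_{p^a\|d}\ \sum_{i=0}^a\lambda(p)^i\mu(p)^{a-i}\le\prod_{p^a\|d}(\lambda(p)+\mu(p))^a.\qedhere
\]
\end{proof}

\subsection{Heights}
Let $Y\ge1$ and $\omega\in\RR$. We regard a reduced fraction $a/q$, with $q\ge1$, as an approximation to $\omega$ of \emph{height} $\max(q,Y|q\omega-a|)$ at length $Y$. The least such height is
\[
h_Y(\omega)=\min_{q\ge1}\max(q,Y\|q\omega\|).
\]
By Dirichlet's approximation theorem, $1\le h_Y(\omega)\le\sqrt Y$.

\begin{lem}\label{lem:height}
Let $K\ge1$.
\begin{enumerate}
\item[(a)] If $\omega$ has an approximation of height exactly $K$, then
\[h_Y(\omega)\ge\min(K,Y/2K).\]
\item[(b)] The number of approximations to $\omega$ of height at most $K$ is
\[O(\log 2K+K^2/Y).\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $a/q$ have height $K$, and let $b/r\ne a/q$ have height $K'$. Then
\[
1\le|qb-ra|\le q|r\omega-b|+r|q\omega-a|\le2KK'/Y,
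\]
which gives (a). For (b), the fractions with $Q\le q<2Q$ lie within $K/(QY)$ of $\omega$ and are at least $1/(4Q^2)$ apart. There are thus at most $1+8KQ/Y$ of them. Now sum over the powers of two $Q\le K$.
\end{proof}

\subsection{The large sieve}
We use the following form \cite{MV}. If $\|\omega_r-\omega_{r'}\|\ge\delta$ for all $r\ne r'$, then, for any complex numbers $a_u$,
\begin{equation}\label{eq:ls}
\sum_r\Big|\sum_{1\le u\le U}a_ue(\omega_ru)\Big|^2\le(U+\delta^{-1})\sum_{1\le u\le U}|a_u|^2.
\end{equation}

\section{Choosing the weights}\label{sec:weights}

In this section $\cP$ is a single set satisfying \eqref{eq:size}. We construct the random $\cP$-numbers to which the circle method will be applied.

\subsection{Blocks}
We need random products of primes whose size is almost deterministic. Confining each prime to a short interval would leave too few choices. Instead we condition on the size of the whole product. If the number of factors is chosen well, this costs only a factor of $2$ per prime.

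\begin{lem}\label{lem:block}
Let the integer $j$ be large in terms of $\kappa$. Let $\cQ$ be a set of at least $j^{2\kappa\sigma}/2$ primes in $(j,j^{2\kappa}]$. Then there are a random product $b$ of primes from $\cQ$ and a real $s$ such that
\[
s-j^{-2}\le\log b\le s,\qquad \tfrac12j\log j\le s\le3\kappa j\log j,
\]
and $b$ is $\lambda$-spread for $\lambda(p)=4j^{1-2\kappa\sigma}1_{\cQ}(p)$.
\end{lem}

\begin{proof}
Let $p_1,p_2,\dots$ be independent and uniform on $\cQ$. Consider the concentration function
\[
F_r=\max_I\PP(\log p_1+\dots+\log p_r\in I),
\]
where $I$ runs over closed intervals of length $j^{-2}$. Thus $F_0=1$. The sum for $r=j$ lies in $[0,2\kappa j\log j]$, so $F_j\ge j^{-4}$.

Choose $r\in\{0,\dots,j\}$ to maximize $2^rF_r$. Then $2^r\ge2^jj^{-4}$, and so $r\ge j/2$. Let $[s-j^{-2},s]$ be an interval attaining $F_r$. Let $b$ be $p_1\cdots p_r$, conditioned on its logarithm lying in this interval. The bounds on $s$ follow from $j^{j/2}\le b\le j^{2\kappa j}$.

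After conditioning, the probability that $v$ given coordinates take given values is at most
\[
|\cQ|^{-v}F_{r-v}/F_r\le(2/|\cQ|)^v,
\]
by the choice of $r$. If $d$ is a product of $v$ primes from $\cQ$, it follows that $\PP(d\mid b)\le(2r/|\cQ|)^v$. Finally, $2r/|\cQ|\le4j^{1-2\kappa\sigma}$.
\end{proof}

\subsection{Adjusting the size and the residue}
Call a reduced class $a\bmod M$ \emph{thick} if
\[
\sum_{p\in\cP,\ p\equiv a\bmod M}p^{-\gamma}=\infty.
\]
Let $G(M)$ be the subgroup of $(\ZZ/M\ZZ)^\times$ generated by the thick classes. Only $O_{\cP,M}(x^\gamma)$ primes of $\cP$ up to $x$ lie outside the thick classes. Since $\gamma<\sigma$, these are negligible in \eqref{eq:size}.

If $\cP$ satisfies \eqref{eq:char}, then $G(M)=(\ZZ/M\ZZ)^\times$ for every $M$. Indeed, the series in \eqref{eq:char} converges for any character trivial on $G(M)$.

\begin{lem}\label{lem:adjust}
Let $M\ge1$, $0<\varepsilon<1$ and $B>0$. There is $W_0\ge1$ such that, for every $W\in[W_0,e^BW_0]$ and every $g\in G(M)$, there is a random $\cP$-number $w$ which is $\frac12p^{-\beta}$-spread and always satisfies
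\[
w\equiv g\bmod M,\qquad|\log(w/W)|\le\varepsilon.
\]
For each $g$, the law of $w$ is a step function of $W$ with finitely many steps.
\end{lem}

\begin{proof}
Put $\varepsilon_1=\varepsilon/3$.

\emph{The residue.} Fix a thick class. There are arbitrarily large $x$ for which $[xe^{-\varepsilon_1/M},x]$ contains at least $4Mx^\beta$ primes of $\cP$ in that class. Otherwise the series defining thickness would converge, as $\beta<\gamma$. A uniform choice among these primes is $p^{-\beta}/(4M)$-spread.

Every $g\in G(M)$ is a product of at most $M$ thick classes. Multiplying independent primes chosen as above, we obtain a $\frac14p^{-\beta}$-spread random $\cP$-number $u_g\equiv g\bmod M$. It satisfies $|\log u_g-\ell_g|\le\varepsilon_1$ for some constant $\ell_g\ge0$. Put $\ell^*=\max_g\ell_g$ and $B'=B+\ell^*$.

\emph{The size.} Let $D=\varepsilon_1^2/(2B'+2)$, and let $x$ be large. By \eqref{eq:size} and the pigeonhole principle, there are primes
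\[
p_1<\dots<p_{2h}\le x,\qquad h\ge x^\sigma/(\log x)^2,
\]
of $\cP$, all in one thick class $a$, whose logarithms lie in an interval of length $D$. Let $\mu_-$ and $\mu_+$ be the means of $\log p$ over the lower and upper halves of this list, and let $\Delta=\mu_+-\mu_-$. Since $p_{i+h}-p_i\ge h$,
\[
h/x\le\Delta\le D.
\]
On either half, $|\log p-\log p_h|$ is at most $D$ and has mean at most $\Delta$. Hence the variance of $\log p$ on either half is at most $D\Delta$.

Let $r=\lceil B'/\Delta\rceil$. For $0\le i\le r$, multiply $i$ independent uniform primes from the upper half by $r-i$ from the lower half. The logarithm of the product has mean $r\mu_-+i\Delta$. Its variance is at most
\[
rD\Delta\le D(B'+1)=\varepsilon_1^2/2.
\]
By Chebyshev's inequality, it is within $\varepsilon_1$ of its mean with probability at least $1/2$. Let $v_i$ be the product, conditioned on this event.

Then $v_i\equiv a^r\bmod M$. By Lemma \ref{lem:spread}, $v_i$ is $\lambda$-spread, where $\lambda$ vanishes off our list and equals $2r/h$ on it. Now
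\[
2r/h\le x^{1-2\sigma+o(1)}\le\tfrac14x^{-\beta}
\]
for large $x$, by \eqref{eq:beta}. Fix such an $x$. Each $v_i$ is then $\frac14p^{-\beta}$-spread.

\emph{Both together.} Define $\log W_0=r\mu_-+\ell^*$. Given $W$ and $g$, put $g'=ga^{-r}$. Then $\log W-\ell_{g'}$ lies in $[r\mu_-,r\mu_-+B']$. Take the largest $i\le r$ with $r\mu_-+i\Delta\le\log W-\ell_{g'}$, and let $w=u_{g'}v_i$, with independent factors. We have $|\log(w/W)|\le2\varepsilon_1+\Delta\le\varepsilon$. The other properties are clear.
\end{proof}

\subsection{Layered random integers}
The following definition lists all that the minor-arc estimates will use.

\begin{defn}
Let $C\ge1$. A random integer $n$ is \emph{$(C,X)$-layered} if $n=b_1\cdots b_Lw$, where the factors are independent random integers, and there are reals $1=Y_0\le Y_1\le\dots\le Y_{L+1}=X$ with the following properties.
\begin{itemize}
\item[(L1)] For $0\le i\le l\le L$,
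\[
\frac{Y_l}{2Y_i}\le b_{i+1}\cdots b_l\le\frac{Y_l}{Y_i},\qquad\text{and}\qquad \frac{X}{20Y_L}\le w\le\frac X{Y_L}.
\]
\item[(L2)] For $0\le l\le L$, we have $Y_l\ge2^l$ and $Y_{l+1}/Y_l\le C\exp((\log Y_l)^{2/3})$.
\item[(L3)] For all $d\ge1$, we have $\PP(d\mid b_1\cdots b_L)\le d^{-\theta}$ and $\PP(d\mid n)\le d^{-\beta}$.
\end{itemize}
\end{defn}

In the next statement, the order of the quantifiers matters: $C$ does not depend on $M$ or $\varepsilon$.

\begin{prop}\label{prop:weights}
For every sufficiently large integer $j_0$, there is $C$ with the following property. Let $M\ge1$ and $0<\varepsilon\le1/10$, and let $Z$ be large in terms of all of the above. Then there is a $(C,5Z)$-layered random $\cP$-number $n=mw$, where $m=b_1\cdots b_L$, such that:
\begin{enumerate}
\item[(a)] the prime factors of $n$ are at most $(\log Z)^\kappa$, and those of $m$ exceed $j_0$;
\item[(b)] there are $g$ uniform on $G(M)$ and $\xi$ uniform on $[1/2,4]$, with $m,g,\xi$ independent, such that
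\[
n\equiv mg\bmod M,\qquad\Big|\log\frac n{Z\zeta\xi}\Big|\le\varepsilon,\qquad\text{where }\zeta=\frac m{Y_L}\in[1/2,1];
\]
\item[(c)] the law of $n\bmod M$ does not depend on $Z$;
\item[(d)] $\max_a\PP(n=a)\ll Z^{-\theta}$, with an implied constant independent of $Z$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{The blocks.} Take $j_0$ so large that, for all $j\ge j_0$, Lemma \ref{lem:block} applies to $\cP\cap(j,j^{2\kappa}]$. Given $M$, take $j_1\ge j_0$ so large that, for $j\ge j_1$, it still applies once we discard the primes outside the thick classes modulo $M$. Let $\cQ_j$ be the whole set for $j_0\le j<j_1$, and the reduced set for $j\ge j_1$.

Call the resulting random integer a \emph{block of type $j$}, and let $s_j$ be the corresponding value of $s$. Note that $s_{j+1}\le24\kappa s_j$.

Let $W_0$ be given by Lemma \ref{lem:adjust} with $B=s_{j_1}+3$, and put $Z'=Z/(2W_0)$. Let $J$ be maximal with $\sum_{j_0\le j\le J}s_j\le\log Z'$. As $Z$ is large, $J\ge j_1$. Take one block of each type $j_0,\dots,J$. Then, for $j=J,J-1,\dots,j_1$ in turn, add as many further blocks of type $j$ as will keep the sum of the values $s_j$ at most $\log Z'$. The room left before step $j$ is less than $s_{j+1}$. Hence each type is used at most $25\kappa$ times in all, and the room left at the end is less than $s_{j_1}$.

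Let $b_1,\dots,b_L$ be these blocks, taken independently and listed in order of increasing type. Let $\log Y_l$ be the sum of the values $s_j$ of the first $l$ blocks. Then
\begin{equation}\label{eq:YL}
2W_0\le Z/Y_L\le2W_0e^{s_{j_1}}.
\end{equation}

\emph{The last factor.} Choose $g$ and $\xi$ independently of each other and of the blocks. By \eqref{eq:YL}, the number $W=\xi Z/Y_L$ lies in $[W_0,e^BW_0]$. Given $g$ and $\xi$, draw $w$ as in Lemma \ref{lem:adjust}, independently of the blocks.

\emph{The layers.} For $j_0$ large, $25\kappa\sum_{j\ge j_0}j^{-2}\le\log2$. Moreover, $Z/(4Y_L)\le w\le5Z/Y_L$. This gives (L1).

Clearly $Y_l\ge2^l$. If $b_{l+1}$ has type $j\ge2j_0$, then $\log Y_l\gg j^2$, while $\log(Y_{l+1}/Y_l)\le3\kappa j\log j$. Thus (L2) holds for $l<L$, with $C$ depending only on $j_0$ and $\kappa$. It holds for $l=L$ when $Z$ is large, since $5Z/Y_L$ stays bounded by \eqref{eq:YL}.

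By Lemmas \ref{lem:spread} and \ref{lem:block}, $m$ is $\lambda$-spread, where $\lambda(p)=0$ for $p\le j_0$ and
\[
\lambda(p)\le100\kappa\sum_{j\ge p^{1/(2\kappa)}}j^{1-2\kappa\sigma}\ll p^{1/\kappa-\sigma}.
\]
By \eqref{eq:theta}, $\lambda(p)\le\frac12p^{-\theta}$ for all $p$ once $j_0$ is large. As $\beta<\theta$, the product $mw$ is $p^{-\beta}$-spread. This gives (L3).

\emph{The remaining properties.} The primes dividing $m$ are at most $J^{2\kappa}$, and $\log Z\ge\sum_{j_0\le j\le J}s_j\ge J^2$ for large $Z$. The factor $w$ is bounded independently of $Z$. This gives (a), and (b) holds by construction.

Blocks of type $j\ge j_1$ lie in $G(M)$, so multiplying by them does not change the law of $g$. Each smaller type occurs exactly once. This gives (c).

Finally, $m$ takes each value with probability at most $(Y_L/2)^{-\theta}$, by (L1) and (L3). Conditioning on $w$ and using \eqref{eq:YL}, we obtain (d).
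\end{proof}

\section{The integral over the major arcs}\label{sec:major}

We return to the setting of Theorem \ref{thm:general}. In regime (A), let $t_i=1/(c_1+\dots+c_k)$ for all $i$. In regime (B), fix $t_1,\dots,t_k\in(0,1/5]$ with $\sum c_it_i=0$. In both cases,
\begin{equation}\label{eq:limit}
N/X\to c_1t_1+\dots+c_kt_k .
\end{equation}

Fix $j_0>2\max|c_i|$, large enough for Proposition \ref{prop:weights} to apply to each $\cP_i$, and such that
\begin{equation}\label{eq:coprime}
k^2\sum_{p>j_0}p^{-2\theta}\le\frac12.
\end{equation}
This fixes a value of $C$ valid for all $i$. Let $T\ge3$ be an integer, to be chosen in \S\ref{sec:conclusion}, and put
\[
M=T!,\qquad\varepsilon=T^{-3}.
\]
Let $n_1,\dots,n_k$ be independent, with $n_i$ given by Proposition \ref{prop:weights} for $\cP_i$ and $Z=t_iX$. We write $m_i,g_i,\xi_i,\zeta_i$ for the associated variables. With $\Sigma=\sum c_in_i$, we have
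\begin{equation}\label{eq:circle}
\PP(\Sigma=N)=\int_{\RR/\ZZ}\prod_{i=1}^kS_{n_i}(c_i\alpha)\,e(-N\alpha)\,d\alpha.
\end{equation}
Our major arcs are
\[
\mathfrak M=\bigcup_{b\bmod M}\Big[\frac bM-\frac TX,\ \frac bM+\frac TX\Big].
\]
They are disjoint for large $X$, and they contain every $\alpha$ with $h_X(\alpha)\le T$. The role of the singular series is played by
\[
\mathfrak S(N)=M\cdot\PP(\Sigma\equiv N\bmod M).
\]

\subsection{The main term}

\begin{prop}\label{prop:major}
There are $\rho>0$ and $T_0$, depending only on the $c_i$ and $t_i$, such that, for $T\ge T_0$ and $X$ large,
\[
\int_{\mathfrak M}\prod_{i=1}^kS_{n_i}(c_i\alpha)\,e(-N\alpha)\,d\alpha\ge\frac{\rho\,\mathfrak S(N)}X.
\]
\end{prop}

\begin{proof}
The integral is real, by symmetry. Summing over $b$, we see that it equals
\[
\frac MX\,\EE\Big(1_{\Sigma\equiv N\bmod M}\int_{-T}^Te\big(u(\Sigma-N)/X\big)\,du\Big).
\]
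Put $V=\sum c_it_i\zeta_i\xi_i$. Then $\Sigma/X=V+O(\varepsilon)$. Replacing $\Sigma/X$ by $V$ therefore changes the inner integral by $O(\varepsilon T^2)=O(1/T)$.

Condition on all $m_i$ and $g_i$. This determines $\Sigma\bmod M$ and the $\zeta_i$, and leaves the $\xi_i$ independent and uniform. The conditional expectation of $e(uV)$ is $O(|u|^{-k})$. So $V$ has a continuous conditional density $f$, and the conditional expectation of the inner integral is $f(N/X)+O(1/T)$.

Whatever the value of $\zeta_i\in[1/2,1]$, the variable $\zeta_i\xi_i$ has density at least $2/7$ on $[1/2,2]$. Hence $f\ge2\rho$ on a fixed neighborhood of $\sum c_it_i$, for some fixed $\rho>0$. By \eqref{eq:limit}, the proposition follows.
\end{proof}

\subsection{The singular series}

\begin{lem}\label{lem:series}
There is a class modulo $M$, independent of $X$, on which $\mathfrak S(N)\ge1$. If \eqref{eq:char} holds, then $\mathfrak S(N)\ge1/2$ whenever $N\equiv c_1+\dots+c_k\bmod2$.
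\end{lem}

\begin{proof}
By Proposition \ref{prop:weights}(c), the function $\mathfrak S$ on $\ZZ/M\ZZ$ does not depend on $X$. Its mean is $1$, and the first claim follows.

Assume \eqref{eq:char}, so that each $g_i$ is uniform on $(\ZZ/M\ZZ)^\times$. By (L3) and \eqref{eq:coprime}, the $m_i$ are pairwise coprime with probability at least $1/2$. Condition on such values. The integers $a_i=c_im_i$ are then pairwise coprime, and $a_i\equiv c_i\bmod2$. By the Chinese remainder theorem,
\[
M\cdot\PP\Big(\sum a_ig_i\equiv N\bmod M\Big)=\prod_{p^v\|M}p^v\,\PP\Big(\sum a_ig_i\equiv N\bmod p^v\Big).
\]

For $p$ odd, at least two of the $a_i$ are prime to $p$, say $a_1$ and $a_2$. For any values of the other variables, the congruence has at least $p^{v-1}(p-2)$ solutions in units $g_1,g_2$. The factor at $p$ is thus at least $p(p-2)/(p-1)^2$.

For $p=2$, some $a_i$ is odd. The other variables then determine $g_i$, and the parity condition ensures that the required value is odd. The factor at $2$ thus equals $2$. Therefore
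\[
\mathfrak S(N)\ge\prod_{p>2}\Big(1-\frac1{(p-1)^2}\Big)\ge\frac12.\qedhere
\]
\end{proof}

\section{The $\ell_2$ and $\ell_\infty$ norms at a given height}\label{sec:norms}

Let $n=b_1\cdots b_Lw$ be any $(C,X)$-layered random integer. For $0\le l\le L$, put
\[
S_l(\omega)=\EE\,e(\omega b_1\cdots b_l),\qquad w_l=b_{l+1}\cdots b_Lw.
\]
By (L1),
\begin{equation}\label{eq:wl}
X/40\le w_lY_l\le X.
\end{equation}
By (L1) and (L3), for $0\le i\le l\le L$,
\begin{equation}\label{eq:atom}
\max_a\PP(b_{i+1}\cdots b_l=a)\le2(Y_l/Y_i)^{-\theta}.
\end{equation}

Fix $1\le H\le\sqrt X$, and consider the arcs of height about $H$:
\[
\mathfrak N=\{\alpha\in\RR/\ZZ:H\le h_X(\alpha)<2H\}.
\]
For $\alpha\in\mathfrak N$, let $q(\alpha)<2H$ be the least denominator attaining $h_X(\alpha)$.

We write $F\lessapprox F'$ to mean that $F\ll_{C,\delta}H^\delta F'$ for every $\delta>0$. Put
\[
E=C\exp\big((\log4H^2)^{2/3}\big),
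\]
so that $1\le E\lessapprox1$. By (L2), $Y_{l+1}/Y_l\le E$ whenever $Y_l\le4H^2$.

\subsection{Passing to a shorter product}
Let $\mathcal I$ be the set of pairs $(l,d)$, with $0\le l\le L$ and $d\ge1$, such that
\begin{equation}\label{eq:I}
H^2/E\le d^2Y_l\le4H^2.
\end{equation}
Since $Y_l\ge2^l$, only $O(\log2H)$ values of $l$ occur in $\mathcal I$.

\begin{lem}\label{lem:stop}
For $\alpha\in\mathfrak N$ and $q=q(\alpha)$,
\[
|S_n(\alpha)|\le\sum_{(l,d)\in\mathcal I,\ d\mid q}\EE\big(1_{\gcd(q,w_l)=d}\,|S_l(\alpha w_l)|\big).
\]
\end{lem}

\begin{proof}
Let $d_l=\gcd(q,w_l)$, which is non-increasing in $l$. Let $\tau$ be the largest $l\le L$ with $d_l^2Y_l\le4H^2$. It exists, since $d_0\le q<2H$ and $Y_0=1$.

If $\tau<L$, then
\[
4H^2<d_{\tau+1}^2Y_{\tau+1}\le Ed_\tau^2Y_\tau.
\]
If $\tau=L$, then $H^2\le X\le EY_L$. In either case, $(\tau,d_\tau)\in\mathcal I$.

The event $\{\tau=l,\ d_l=d\}$ depends only on $b_{l+1},\dots,b_L,w$. These are independent of $b_1\cdots b_l$. Hence
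\[
S_n(\alpha)=\sum_{(l,d)\in\mathcal I,\ d\mid q}\EE\big(1_{\tau=l,\ d_l=d}\,S_l(\alpha w_l)\big).
\]
Take absolute values, and then drop the condition $\tau=l$.
\end{proof}

For the rest of this section, fix $(l,d)\in\mathcal I$ and a value $z$ taken by $w_l$. Write $Y=Y_l$ and
\[
\mathfrak N_{d,z}=\{\alpha\in\mathfrak N:\gcd(q(\alpha),z)=d\}.
\]
Let $\alpha\in\mathfrak N_{d,z}$, and let $a/q$ be the approximation to it with $q=q(\alpha)$. Then $(az/d)/(q/d)$ is a reduced fraction. As an approximation to $\alpha z$ at length $Y$, it has height
\[
K=\frac1d\max(q,\ zY|q\alpha-a|).
\]
By \eqref{eq:wl}, $H/(40d)\le K\le2H/d$. Hence, by \eqref{eq:I},
\begin{equation}\label{eq:K}
\sqrt Y/80\le K\le2\sqrt{EY}.
\end{equation}

\subsection{The $\ell_2$ bound}

\begin{prop}\label{prop:l2}
We have
\[
\int_{\mathfrak N_{d,z}}|S_l(\alpha z)|^2\,d\alpha\lessapprox\frac dX\Big(\frac Hd\Big)^{2-2\theta}.
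\]
\end{prop}

\begin{proof}
Fix $\omega\in[0,1)$. We count the $\alpha\in\mathfrak N_{d,z}$ with $\alpha z\equiv\omega\bmod1$. Translating the fraction above by an integer, we see that each such $\alpha$ gives an approximation $a'/q'$ to $\omega$ of height at most $2\sqrt{EY}$, where
\[
q=dq',\qquad a'\equiv a\cdot(z/d)\bmod q',\qquad\alpha-\frac aq=\frac1z\Big(\omega-\frac{a'}{q'}\Big).
\]
By Lemma \ref{lem:height}(b), the number of possible $a'/q'$ is $\lessapprox1$. Since $z/d$ is prime to $q'$, each of them determines $a\bmod q'$. This leaves at most $d$ choices for $a\bmod q$, and so at most $d$ choices for $\alpha$.

The map $\alpha\mapsto\alpha z$ therefore has $\lessapprox d$ preimages in $\mathfrak N_{d,z}$ over each point. By Parseval's identity, \eqref{eq:wl} and \eqref{eq:atom},
\[
\int_{\mathfrak N_{d,z}}|S_l(\alpha z)|^2\,d\alpha\lessapprox\frac dz\int_0^1|S_l(\omega)|^2\,d\omega\ll\frac{dY}X\,Y^{-\theta}.
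\]
It remains to recall that $Y\le4(H/d)^2$.
\end{proof}

\subsection{The $\ell_\infty$ bound}

\begin{prop}\label{prop:linf}
For $\alpha\in\mathfrak N_{d,z}$, we have $|S_l(\alpha z)|\lessapprox(H/d)^{1/2-\theta}$.
\end{prop}

\begin{proof}
Put $\omega=\alpha z$. By \eqref{eq:I}, it suffices to show that $|S_l(\omega)|^2\lessapprox Y^{1/2-\theta}$. This is trivial for $l=0$, so let $l\ge1$. By \eqref{eq:K} and Lemma \ref{lem:height}(a),
\[
h:=h_Y(\omega)\ge\frac{\sqrt Y}{80\sqrt E}.
\]

Let $i<l$ be maximal with $Y_i\le\sqrt Y$. Put $U=Y_i$ and $V=Y/Y_i$, so that $U\le\sqrt Y$ and $V\le E\sqrt Y$. The random integers $u=b_1\cdots b_i\le U$ and $v=b_{i+1}\cdots b_l\le V$ are independent. By the Cauchy--Schwarz inequality and \eqref{eq:atom},
\[
|S_l(\omega)|^2\le2V^{-\theta}\sum_{1\le r\le V}|\EE\,e(\omega ru)|^2.
\]

By the definition of $h$, we have $\|\omega r\|\ge h/Y$ for every integer $0<r<h$. Split $[1,V]$ into at most $V/h+1$ half-open intervals of length at most $h$. On each of them, the points $\omega r$ are $(h/Y)$-separated. Applying \eqref{eq:ls} on each interval, and using \eqref{eq:atom} again, we get
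\[
|S_l(\omega)|^2\le4(UV)^{-\theta}\Big(\frac Vh+1\Big)\Big(U+\frac Yh\Big)\ll E^2Y^{1/2-\theta}.\qedhere
\]
\end{proof}

\section{The integral over the minor arcs}

We now multiply the two bounds at each height and sum over the heights. Put
\[
\eta=\tfrac12\min\Big(k\theta-\frac k2-1,\ k\beta-2\Big).
\]
This is positive, by \eqref{eq:theta} and \eqref{eq:beta}.

\begin{prop}\label{prop:minor}
If $n$ is $(C,X)$-layered, then, for every $T\ge1$,
\[
\int_{h_X(\alpha)\ge T}|S_n(\alpha)|^k\,d\alpha\ll_C\frac{T^{-\eta}}X.
\]
\end{prop}

\begin{proof}
Keep the notation of \S\ref{sec:norms}. We have
\[
(k-2)\Big(\frac12-\theta\Big)+2-2\theta=-\Big(k\theta-\frac k2-1\Big)\le-2\eta,
\]
and $H/d\ge1/2$ for $(l,d)\in\mathcal I$. So Propositions \ref{prop:l2} and \ref{prop:linf} give
\begin{equation}\label{eq:lk}
\int_{\mathfrak N_{d,z}}|S_l(\alpha z)|^k\,d\alpha\lessapprox\frac dX\Big(\frac Hd\Big)^{-2\eta}.
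\end{equation}

By the divisor bound, the sum in Lemma \ref{lem:stop} has $\lessapprox1$ terms for each $\alpha$. By (L3), $\PP(d\mid w_l)\le d^{-\beta}$. H\"older's inequality, applied to the sum and then to the expectation, yields
\[
|S_n(\alpha)|^k\lessapprox\sum_{(l,d)\in\mathcal I}d^{-(k-1)\beta}\,\EE\big(1_{\gcd(q(\alpha),w_l)=d}\,|S_l(\alpha w_l)|^k\big).
\]

Integrate over $\mathfrak N$ and use \eqref{eq:lk}. The set $\mathfrak N_{d,w_l}$ is empty unless $d\mid w_l$, so we gain one more factor of $d^{-\beta}$. Thus
\[
\int_{\mathfrak N}|S_n(\alpha)|^k\,d\alpha\lessapprox\frac{H^{-2\eta}}X\sum_{d\le2H}d^{\,1-k\beta+2\eta}\le\frac{H^{-2\eta}}X\sum_{d\le2H}\frac1d.
\]
The left side is therefore $O_C(H^{-\eta}/X)$. Summing over $H=T,2T,4T,\dots$ up to $\sqrt X$ completes the proof.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

\subsection{Proof of Theorem \ref{thm:general} and of the Main Theorem}
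We use the notation of \S\ref{sec:major}. Each $n_i$ is $(C,X_i)$-layered, with $X_i=5t_iX$. From the definition of the height,
\[
h_{X_i}(c_i\alpha)\ge\frac{\min(1,5t_i)}{|c_i|}\,h_X(\alpha).
\]
Hence $h_{X_i}(c_i\alpha)\gg T$ for $\alpha\notin\mathfrak M$. Multiplication by $c_i$ preserves Lebesgue measure on $\RR/\ZZ$. So, for $T$ large, H\"older's inequality and Proposition \ref{prop:minor} give
\begin{equation}\label{eq:minortotal}
\int_{(\RR/\ZZ)\setminus\mathfrak M}\prod_{i=1}^k|S_{n_i}(c_i\alpha)|\,d\alpha\le\frac{C_1T^{-\eta}}X.
\end{equation}
Here $C_1$ depends only on $C$, the $c_i$, the $t_i$ and our fixed parameters. In particular, it does not depend on $T$.

Now fix a large $T\ge T_0$ with $C_1T^{-\eta}\le\rho/4$. This fixes $M$ and $\varepsilon$. Let $X$ be large. By \eqref{eq:circle}, Proposition \ref{prop:major} and \eqref{eq:minortotal},
\[
\PP(\Sigma=N)\ge\frac\rho{4X}\qquad\text{whenever }\mathfrak S(N)\ge\frac12.
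\]
By Lemma \ref{lem:series}, this applies to all $N$ in some class modulo $M$. Under \eqref{eq:char}, it applies to all $N\equiv\sum c_i\bmod2$.

Every outcome with $\Sigma=N$ is counted by $R(N,X)$. Indeed, the prime factors of $n_i$ lie in $\cP_i$ and are at most $(\log t_iX)^\kappa\le(\log X)^\kappa$. Moreover, $n_i\le N=X$ in regime (A), and $n_i\le5t_iX\le X$ in regime (B).

By Proposition \ref{prop:weights}(d), each value of $(n_1,\dots,n_k)$ has probability $O(X^{-k\theta})$. Hence $R(N,X)\gg X^{k\theta-1}$, which proves Theorem \ref{thm:general}.

For the Main Theorem, take $k=3$, $c_i=1$ and $\cP_i=\cP$. Take $\gamma=3/4$, and $\kappa$ so large that $\sigma-1/\kappa>5/6$. \qed

\subsection{Proof of Corollary \ref{cor:smooth}}
Choose $6<\kappa'<\kappa$. Then choose $\sigma<1$ and $\theta$ with $5/6<\theta<\sigma-1/\kappa'$.

For $i=1,2,3$, let $\cP_i$ consist of the odd primes $p$ with $\lfloor\log_2p\rfloor\equiv i\bmod3$. These sets are disjoint. By the prime number theorem for a fixed arithmetic progression, they satisfy \eqref{eq:size}, and also \eqref{eq:char} with $\gamma=3/4$. We apply Theorem \ref{thm:general}(ii) with $\kappa'$ in place of $\kappa$.

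For (a), take $(c_1,c_2,c_3)=(1,1,1)$ if $N$ is odd, and $(1,1,2)$ if $N$ is even.

For (b) and (c), take $(c_1,c_2,c_3)=(1,1,-2)$ and $N=0$. Since $3\theta-1>3/2$, for large $X$ we obtain at least $X^{3/2}$ triples
\[
(a,b,c)=(n_1,n_2,2n_3),\qquad a+b=c,
\]
with $abc$ being $(\log X)^{\kappa'}$-smooth. Each triple is coprime, because $\cP_1$ and $\cP_2$ are disjoint.

At most $X$ of these triples have $c\le\sqrt X$. For all the others, $(\log X)^{\kappa'}\le(\log c)^\kappa$ once $X$ is large. Letting $X\to\infty$ proves (b).

Finally, take $X=\exp(s^{1/\kappa})$. Every prime factor of $abc$ is then at most $s$, and so is among the first $s$ primes. This proves (c). \qed

\end{document}
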